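# Totally invariant subvarieties of smooth and toric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an int-amplified endomorphism of a smooth projective variety, we prove that totally invariant subvarieties have smooth analytic branches and that totally invariant divisors have normal crossings. We deduce that projective space is the only smooth projective variety having an ample prime divisor totally invariant under an endomorphism of degree greater than one. We also prove that, on a projective toric variety with torsion-free class group, a single automorphism takes all totally invariant subvarieties to torus orbit closures.

## 1. Introduction

We work over $\mathbb C$. Varieties and subvarieties are irreducible, and closed subsets carry their reduced structure.

Let $f$ be a surjective endomorphism of a projective variety $X$. A closed subset $Z$ is *totally invariant* if $f^{-1}(Z)=Z$, and *totally periodic* if it is totally invariant under an iterate. The map $f$ is *int-amplified* if $f^*H-H$ is ample for some ample Cartier divisor $H$. This includes polarized endomorphisms ($f^*H\sim qH$ with $q>1$), and so all endomorphisms of $\mathbb P^n$ of degree greater than one.

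### Previous results

Zhang [Zh] proved that a totally invariant prime divisor in $\mathbb P^3$ is a plane or one of four cubics. Höring [Hö] excluded the cubics. Mabed [Ma] treated divisors with isolated singularities, and Broustet–Höring [BH26] treated divisors in $\mathbb P^4$. The strongest results I know are the following.

* Luo–Meng [LM] proved that every totally invariant subvariety of $\mathbb P^n$ is linear. Matsuzawa–Yoshikawa [MY] proved that all of them are coordinate subspaces in one system of coordinates.
* Let $D$ be a totally invariant divisor of a polarized endomorphism of a smooth projective variety $X$. Broustet–Höring proved that $(X,D)$ is log canonical [BH14], and that every component of $\operatorname{Sing}D$ has codimension one in $D$ [BH26]. So $D$ is smooth if it is normal.
* Hwang–Nakayama [HN] proved that a Fano manifold of Picard number one is $\mathbb P^n$ if it has an endomorphism of degree greater than one that is étale outside a totally invariant divisor.

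### New results

**Theorem A.** *Let $f$ be an int-amplified endomorphism of a smooth projective variety $X$, and let $Z$ be a totally periodic closed subset of pure dimension $d$. At each point $x\in Z$, the analytic branches $Z_1,\dots,Z_r$ of $Z$ are smooth, and the lines $\bigwedge^dT_xZ_i\subset\bigwedge^dT_xX$ are linearly independent.*

*In particular, every totally invariant subvariety has smooth normalization, and every totally invariant reduced divisor has normal crossings.*

This strengthens the results of [BH14, BH26] quoted above. It determines the singularities of a divisor at every point, and it applies in every codimension.

**Theorem B.** *Let $X$ be a smooth projective variety of dimension $n$, and let $f$ be a surjective endomorphism of degree greater than one. If $D$ is an ample prime divisor with $f^{-1}(D)=D$, then $X\cong\mathbb P^n$ and $D$ is a hyperplane.*

Thus Zhang's theorem holds without exceptions, in every dimension, and without assuming that the ambient manifold is projective space. In Picard number one every prime divisor is ample, so Theorem B removes the étaleness hypothesis from [HN]: any nonzero totally invariant divisor forces $X\cong\mathbb P^n$.

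**Theorem C.** *Let $X$ be a normal projective toric variety with torsion-free class group, for example a smooth projective toric variety or a weighted projective space. Let $f$ be any int-amplified endomorphism of $X$. Then there is $g\in\operatorname{Aut}(X)$ such that $g(Z)$ is a torus orbit closure for every totally periodic subvariety $Z$.*

The case $X=\mathbb P^n$ is the theorem of [MY], which contains [LM]. Neither is used in our proof. Conversely, every orbit closure is totally invariant under the toric power maps.

Two examples show that these statements are sharp. In both, $\mathbb Z/3$ permutes the coordinates of $\mathbb P^2$ cyclically.

1. The quotient $\mathbb P^2/(\mathbb Z/3)$ is Zhang's cubic $X_3^3+X_0X_1X_2=0$. It is toric, because the action is diagonalizable, and its class group is $\mathbb Z\oplus\mathbb Z/3$. The map $[x^2:y^2:z^2]$ descends to it. The image of $\{xyz=0\}$ is a totally invariant ample irreducible nodal curve. So Theorem B needs smoothness, and Theorem C needs torsion-freeness.
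2. Let $\mathbb Z/3$ also act by translations on an elliptic curve $E$. The product of $[4]$ and the sixteenth power map descends to the smooth variety $(E\times\mathbb P^2)/(\mathbb Z/3)$. The image of $E\times\{xyz=0\}$ is a singular totally invariant prime divisor. So the normal crossings in Theorem A need not be simple.

### Method

Write $\widetilde\omega_Z$ for the direct image of the canonical sheaf of a resolution of $Z$. We show that $\Omega_X^d\to\widetilde\omega_Z$ is surjective, and that this forces the branches to be smooth.

The use of traces of differential forms follows Kawakami–Totaro [KT] and Totaro [To]. For $X=\mathbb P^n$, the cokernel of this map appears in [MY]. They show that it vanishes in codimension one, because pull-back on it is both injective and nilpotent there. The main new ingredients here are nilpotence in every codimension (Proposition 4.1), a smoothness criterion (Proposition 3.1), and the simultaneous linearization in Section 6.

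## 2. Invariant sets and traces

We prove Theorem A in the following slightly more general setting.

**(†)** *The map $f$ is an int-amplified endomorphism of a projective variety $\overline X$, and $X\subset\overline X$ is a nonempty smooth open subset with $f^{-1}(X)=X$.*

Then $f:X\to X$ is finite, flat and surjective. Its iterates also satisfy (†). The next lemma is well known; compare [Me].

**Lemma 2.1.** *Assume (†).*

*(a) If $Z\subset X$ is closed and $f^{-1}(Z)\subset Z$, then $Z$ is totally invariant and its components are totally periodic.*

*(b) If $S\subsetneq Z$ are totally invariant subvarieties, then $\deg(f|_S)<\deg(f|_Z)$.*

*Proof.* (a) The descending chain $f^{-k}(Z)$ stabilizes, so surjectivity gives $f^{-1}(Z)=Z$. Let $\Gamma$ be the finite set of generic points of $Z$. Finiteness of $f$ gives $f^{-1}(\Gamma)\subset\Gamma$. By surjectivity, $f^{-1}$ permutes $\Gamma$. Since $f$ is open, taking preimages commutes with taking closures.

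(b) Replace $S,Z$ by their closures in $\overline X$, of dimensions $s<d$. Choose $\lambda>1$ with $f^*H-\lambda H$ ample, and put $H_k=f^{k*}H$. Then $H_k-\lambda^kH$ is nef. After replacing $H$ by a multiple, $S$ is a component of a proper intersection of $Z$ with $d-s$ members of $|H|$. Hence
$$
\deg(f|_S)^k(H^s\cdot S)=H_k^s\cdot S\le H_k^s\cdot H^{d-s}\cdot Z\le\lambda^{-k(d-s)}\deg(f|_Z)^k(H^d\cdot Z).
$$
Let $k\to\infty$. ∎

Let $g:V\to U$ be a finite surjective morphism of varieties. The field trace, divided by $\deg g$, defines a map $\tau=\tau_{V/U}$ on rational $p$-forms. It is transitive in towers, and
$$
\tau(1)=1,\qquad \tau(a\,g^*\alpha)=\tau(a)\,\alpha\quad(a\in\mathbb C(V)).\tag{1}
$$
If $U$ and $V$ are smooth, $\tau$ preserves regular forms. This standard fact is checked in codimension one, where $g$ is étale locally of the form $t\mapsto t^e$.

Restriction of a form to a subvariety always means pull-back to its smooth locus.

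**Lemma 2.2.** *Suppose $U,V$ are smooth and $\deg g=\delta$. For each subvariety $W\subset U$ there are components $W_1,\dots,W_\delta$ of $g^{-1}(W)$, possibly repeated, such that every regular form $\beta$ on $V$ satisfies*
$$
\tau(\beta)|_W=\frac1\delta\sum_{i=1}^\delta\tau_{W_i/W}(\beta|_{W_i}).
$$

*Proof.* Let $g':V'\to U$ be the normalization of $U$ in a Galois closure of $\mathbb C(V)/\mathbb C(U)$. Let $g_1,\dots,g_\delta:V'\to V$ be the $U$-morphisms. Then
$$
g'^*\tau(\beta)=\frac1\delta\sum_i g_i^*\beta
$$
holds generically, and hence everywhere on a resolution $Y$ of $V'$.

Choose a subvariety $W'\subset V'$ dominating $W$, and a subvariety of $Y$ dominating $W'$. Restrict the identity to the latter. Dominant maps are injective on rational forms, so the identity holds on $W'$. Put $W_i=g_i(W')$ and apply $\tau_{W'/W}$. ∎

For a closed subset $A$ of a smooth variety, let $\mathcal K_A^p\subset\Omega^p$ be the coherent sheaf of forms restricting to zero on every component of $A$. Lemma 2.2 gives
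$$
\tau\bigl(g_*\mathcal K^p_{g^{-1}(A)}\bigr)\subset\mathcal K_A^p.\tag{2}
$$

**Lemma 2.3.** *Assume (†). Let $\mathcal Q$ be one of the following sheaves:*

*(i) $\operatorname{coker}(\Omega_X^d\to\widetilde\omega_Z)$, where $Z$ is totally invariant of pure dimension $d$;*

*(ii) $\mathcal K^p_{A\cap B}/(\mathcal K_A^p+\mathcal K_B^p)$, where $A,B$ are totally invariant and have smooth components.*

*Then $f^*:\mathcal Q\to f_*\mathcal Q$ is injective, and $\operatorname{Supp}\mathcal Q$ is totally invariant.*

*Proof.* The formation of $\mathcal Q$ commutes with étale base change. Let $U\to X$ be étale, with $U$ connected and affine. Let $g:V\to U$ be a connected component of the base change of $f$. We claim that $g^*:\mathcal Q(U)\to\mathcal Q(V)$ is injective.

In case (i), suppose $g^*\alpha$ is the restriction of $\beta\in\Omega^d(V)$. By Lemma 2.2, $\alpha$ is the restriction of $\tau(\beta)$. In case (ii), suppose $g^*\alpha=\beta_A+\beta_B$ with $\beta_A\in\mathcal K^p_A(V)$ and $\beta_B\in\mathcal K^p_B(V)$. Then $\alpha=\tau(\beta_A)+\tau(\beta_B)$, and (2) applies. This proves the claim and the first assertion.

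Now let $x\notin\operatorname{Supp}\mathcal Q$ be a closed point. Choose an étale neighbourhood $(U,u)$ of $f(x)$ such that $(x,u)$ is the only point over $u$ in its connected component $V$. After shrinking $U$, we have $\mathcal Q|_V=0$. The claim gives $f(x)\notin\operatorname{Supp}\mathcal Q$. Apply Lemma 2.1(a). ∎

## 3. A smoothness criterion

**Proposition 3.1.** *Let $Z$ be reduced, of finite type and of pure dimension $d$. If $\Omega_Z^d\to\widetilde\omega_Z$ is surjective, then the normalization $Z^\nu$ is smooth and $\nu:Z^\nu\to Z$ is unramified.*

*Proof.* We may assume $d\ge1$. Let $(A,\mathfrak m)$ be the local ring of $Z^\nu$ at a closed point $z$, and put $\mathfrak a=\mathfrak m_{\nu(z)}A$. Choose a minimal reduction $\mathfrak q=(x_1,\dots,x_d)$ of $\mathfrak a$. It suffices to prove $\mathfrak q=\mathfrak m$.

Take a projective log resolution $Y\to\operatorname{Spec}A$ with $\mathfrak a\mathcal O_Y=\mathfrak q\mathcal O_Y=\mathcal O_Y(-E)$. The reduced closed fibre $F=E_{\rm red}$ is connected, since $A$ is normal. Put $M=H^0(Y,\omega_Y)$.

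By hypothesis, $M$ is generated by forms $du_1\wedge\dots\wedge du_d$ with $u_i\in\mathfrak a$. Each $du_i$ is a section of $\Omega_Y^1(\log F)(-E)$. Therefore
$$
M=H^0(Y,\omega_Y(F-dE)).\tag{3}
$$

By relative Kawamata–Viehweg vanishing, $\omega_Y(-\lfloor cE\rfloor)$ has no higher cohomology for rational $c\ge0$. Taking $c=j$ and $c=j-\varepsilon$, this applies to $\omega_Y(-jE)$ for $j\ge0$ and to $\omega_Y(F-jE)$ for $j\ge1$. So for $j\ge1$ the sheaf $\omega_F(-jE)$ has no higher cohomology, and
$$
H^0(\omega_F(-jE))=H^0(\omega_Y(F-jE))\big/H^0(\omega_Y(-jE)).\tag{4}
$$
For $1\le j\le d-1$ we have $F-dE\le-jE\le F-jE\le0$. By (3), the quotient (4) is then zero.

As in the usual proof of Skoda's theorem [La, §9.6], consider the exact Koszul complex of $x_1,\dots,x_d$:
$$
0\to\mathcal O_Y\to\mathcal O_Y(-E)^{\oplus d}\to\dots\to\mathcal O_Y(-(d-1)E)^{\oplus d}\to\mathcal O_Y(-dE)\to0.
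$$
After tensoring with $\omega_Y$, no term has higher cohomology. Hence $H^0(\omega_Y(-dE))\subset\mathfrak qM$. After tensoring with $\omega_F$, the $d-1$ middle terms have no cohomology at all. Hence
$$
H^0(\omega_F(-dE))\cong H^{d-1}(\omega_F)\cong H^0(\mathcal O_F)^\vee=\mathbb C.
$$
With (3) and (4), this gives $\operatorname{length}(M/\mathfrak qM)\le1$.

Since $M$ has rank one and $\mathfrak q$ is a parameter ideal, the multiplicities satisfy
$$
e(\mathfrak m)\le e(\mathfrak q)=e(\mathfrak q,M)\le\operatorname{length}(M/\mathfrak qM)\le1.
$$
The completion of $A$ is a domain, so $A$ is regular by Nagata's multiplicity one criterion [Na, Theorem 40.6]. Then $\operatorname{length}(A/\mathfrak q)=e(\mathfrak q)=1$. ∎

## 4. Proof of Theorem A

A totally invariant point need not be attracting: consider the origin for $(z,w)\mapsto(z+w^2,z^2)$. Nevertheless, ramification is enough to contract canonical forms.

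**Proposition 4.1.** *Let $h$ be a finite surjective endomorphism of a normal variety $Z$. Let $\xi$ be a point, not necessarily closed, such that $h(\xi)=\xi$ and $h$ is ramified at $\xi$. Then for every $j$,*
$$
h^{k*}\widetilde\omega_{Z,\xi}\subset\mathfrak m_\xi^j\,\widetilde\omega_{Z,\xi}\qquad\text{for all }k\gg0.
$$

*Proof.* Let $(A,\mathfrak m)$ be the strict henselization of $\mathcal O_{Z,\xi}$. By excellence, $A$ and its completion $\widehat A$ are normal domains. Extend $h^*$ to a local endomorphism $\varphi$ of $A$. It is injective, because $A$ is algebraic over $\mathcal O_{Z,\xi}$. It is bijective on the residue field $\overline{\kappa(\xi)}$, because $h$ is finite. Ramification means that $\varphi(\mathfrak m)A\ne\mathfrak m$.

*Step 1: contracted functions.* For $l\ge2$ define the ideal
$$
I_l=\{a\in A:\varphi^k(a)\in\mathfrak m^l\text{ for }k\gg0\}\supset\mathfrak m^l.
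$$
The map $\varphi$ is injective on the Artinian ring $A/I_l$ and bijective on its residue field. Comparing lengths shows that it is an automorphism of $A/I_l$.

An automorphism preserves the powers of the maximal ideal. So $\varphi$ is injective on $A/(I_{l+1}+\mathfrak m^l)$, which gives
$$
I_l\subset I_{l+1}+\mathfrak m^l.
$$
Moreover $I_2\ne\mathfrak m^2$. Otherwise $\varphi$ would be bijective on $A/\mathfrak m^2$, and Nakayama's lemma would give $\varphi(\mathfrak m)A=\mathfrak m$.

We can therefore choose $g_l\in I_l$ with $g_2\notin\mathfrak m^2$ and $g_{l+1}\equiv g_l\pmod{\mathfrak m^l}$. These converge to a nonzero $g\in\widehat A$.

*Step 2: a uniform bound on their orders.* Choose a resolution $Y\to\operatorname{Spec}\mathcal O_{Z,\xi}$ with $\mathfrak m_\xi\mathcal O_Y=\mathcal O_Y(-E)$. Let $Y_A$ and $Y_{\widehat A}$ be its base changes. They have the same closed fibre $Y_0$ and the same completed local rings along it.

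The scheme $Y_{\widehat A}$ is flat over $Y$, and its fibre over the generic point of $Y$ is the spectrum of a localization of $\widehat A$. So it is integral and birational to $\operatorname{Spec}\widehat A$. Thus $\operatorname{ord}_y g<\infty$ for every $y\in Y_0$. The sets
$$
\{y\in Y_0:\operatorname{ord}_yg\ge l\}=\{y\in Y_0:\operatorname{ord}_yg_l\ge l\}
$$
are closed and decreasing, and their intersection is empty. So one of them is empty, and there is $C>0$ such that
$$
\operatorname{ord}_yg_l\le C\qquad(y\in Y_0,\ l>C).\tag{5}
$$

*Step 3: log discrepancies tend to infinity.* Let $v=\operatorname{ord}_{E_0}$ for a component $E_0$ of $E$. The valuation $v_k=v\circ h^{k*}$ is divisorial and centred at $\xi$. Write $v_k=e\cdot\operatorname{ord}_P$, with $P$ a prime divisor on a smooth model $Y'\to Y$. Its log discrepancy is $a_Y(v_k)=e(1+\operatorname{ord}_PK_{Y'/Y})$. For nonzero $\alpha\in\widetilde\omega_{Z,\xi}=H^0(\omega_Y)$, the ramification formula gives
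$$
1+\operatorname{ord}_{E_0}(h^{k*}\alpha)=e(1+\operatorname{ord}_P\alpha)\ge a_Y(v_k).\tag{6}
$$

Extend $v$ to a valuation $v'$ of $\operatorname{Frac}A$ centred at $\mathfrak m$. Then $v'\circ\varphi^k$ extends $v_k$ and has a centre $y\in Y_0$. On a smooth variety, a function of order at most $C$ at a point has log canonical threshold at least $1/C$ there [La, Proposition 9.5.13]. Apply this to $g_l$ on an étale neighbourhood where it is defined. Since étale base change preserves log discrepancies, (5) gives
$$
C\,a_Y(v_k)\ge v'(\varphi^kg_l)\ge l\qquad\text{for each fixed }l>C\text{ and all }k\gg0.
$$
So $a_Y(v_k)\to\infty$.

By (6), for each $b$ we get $h^{k*}H^0(\omega_Y)\subset H^0(\omega_Y(-bE))$ for $k\gg0$. Finally, $\bigoplus_{b\ge0}H^0(\omega_Y(-bE))$ is a finitely generated module over the Rees algebra of $\mathfrak m_\xi$. Hence $H^0(\omega_Y(-bE))\subset\mathfrak m_\xi^jH^0(\omega_Y)$ for $b\gg0$. ∎

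**Proof of Theorem A, under (†).** We replace $f$ by iterates freely. Let $\mathcal Q=\operatorname{coker}(\Omega_X^d\to\widetilde\omega_Z)$, which is supported in $\operatorname{Sing}Z$. Suppose $\mathcal Q\neq0$. Let $S$ be a component of its support, with generic point $\eta$. By Lemmas 2.1 and 2.3, we may assume that $S$ and all components of $Z$ are totally invariant.

Let $h$ be the lift of $f$ to $Z^\nu$. Then $h^{-1}$ permutes the finite set $\nu^{-1}(\eta)$. So we may assume $h^{-1}(\xi)=\{\xi\}$ for each $\xi$ in this set.

The residue degree of $h$ at $\xi$ is $\deg(f|_S)$. If $h$ were unramified there, $(h_*\mathcal O_{Z^\nu})_\xi$ would be generated by $\deg(f|_S)$ elements. But its rank is $\deg(f|_{Z'})$ for a component $Z'\supsetneq S$ of $Z$, which contradicts Lemma 2.1(b).

So Proposition 4.1 applies at every $\xi$ over $\eta$. For every $j$, it gives $f^{k*}\widetilde\omega_{Z,\eta}\subset\mathfrak m_\eta^j\widetilde\omega_{Z,\eta}$ when $k\gg0$. Since $\mathcal Q_\eta$ has finite length, the map
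$$
f^{k*}:\mathcal Q_\eta\to(f^k_*\mathcal Q)_\eta=\mathcal Q_\eta
$$
is zero for large $k$. It is injective by Lemma 2.3, a contradiction. Hence $\mathcal Q=0$.

By Proposition 3.1, the branches $Z_i$ at any point $x$ are smooth, and $\widetilde\omega_Z$ is analytically $\bigoplus_i\omega_{Z_i}$ near $x$. So $\bigwedge^dT_x^*X\to\bigoplus_i\bigwedge^dT_x^*Z_i$ is surjective, which is the asserted independence. For divisors, it says that the conormal lines of the branches are independent. This is the normal crossing condition. ∎

## 5. Proof of Theorem B

We use three published theorems.

* **Serre [Se].** If $X$ is smooth and projective and $f^*H\sim qH$ with $H$ ample, then the eigenvalues of $f^*$ on $H^i(X,\mathbb C)$ have modulus $q^{i/2}$.
* **Ambro–Fujino vanishing [Fu, Theorem 2.2].** Let $(V,\Delta)$ be a projective log canonical pair with $-(K_V+\Delta)$ ample, and let $W$ be a nonempty union of log canonical centres. Then $\mathcal O_V$ and $\mathcal I_W$ have no higher cohomology. In particular $\chi(\mathcal O_W)=1$.
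* **Wahl [Wa].** If $X$ is smooth and projective of dimension $n\ge2$, $L$ is ample and $H^0(T_X\otimes L^{-1})\ne0$, then $(X,L)\cong(\mathbb P^n,\mathcal O(1))$.

The case $n=1$ follows from the Hurwitz formula, so let $n\ge2$. We have $f^*D=qD$ with $q^n=\deg f>1$. So $f$ is polarized, and $D$ has normal crossings by Theorem A. In particular $\mathcal K_D^p=\Omega_X^p(\log D)(-D)$.

By (1) and (2), $\mathcal K_D^p$ is a direct summand of $f^k_*\mathcal K_D^p$. If $L$ is ample and $f^*L\cong L^q$, the projection formula and Serre vanishing give
$$
H^i(X,\mathcal K_D^p\otimes L)\hookrightarrow H^i(X,\mathcal K_D^p\otimes L^{q^k})=0\qquad(i>0,\ k\gg0).\tag{7}
$$
This is a case of Totaro's logarithmic Bott vanishing [To].

*Step 1: the Picard number is one.* Put $\mathcal E=\Omega_X^1(\log D)$. By (7) with $L=\mathcal O_X(D)$, neither $\mathcal O_X$ nor $\mathcal E$ has higher cohomology. Consider the residue sequence
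$$
0\to\Omega_X^1\to\mathcal E\to\nu_*\mathcal O_{D^\nu}\to0.
$$
The connecting map $\mathbb C=H^0(\mathcal O_{D^\nu})\to H^1(\Omega_X^1)$ is surjective with nonzero target, so it is bijective. Thus $X$ has Picard number one. Also $h^0(\mathcal E)=h^0(\Omega_X^1)=h^1(\mathcal O_X)=0$. Therefore
$$
\chi(\mathcal O_X)=1,\qquad\chi(\mathcal E)=0.\tag{8}
$$

*Step 2: $-(K_X+D)$ is ample.* The determinant of the natural injection $f^*\mathcal E\to\mathcal E$ vanishes on an effective divisor numerically equivalent to $-(q-1)(K_X+D)$. Suppose this divisor is zero. Then $f^*\mathcal E\cong\mathcal E$, so the rational Chern classes of $\mathcal E$ vanish by Serre's theorem. Riemann–Roch gives $\chi(\mathcal E)=n\chi(\mathcal O_X)$, contradicting (8). So the divisor is nonzero, and hence ample. In particular $X$ is Fano and $\operatorname{Pic}X\cong\mathbb Z$.

*Step 3: $D$ is smooth.* Let $r$ be the largest number of branches of $D$ at a point, and suppose $r\ge2$. The locus $W$ of points with $r$ branches is smooth and closed, and $W'=\nu^{-1}(W)\to W$ is étale of degree $r$.

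Write $K_{D^\nu}+\Gamma=\nu^*(K_X+D)$, where the conductor $\Gamma$ is a normal crossing divisor. Then $W$ and $W'$ are unions of log canonical centres of $(X,D)$ and $(D^\nu,\Gamma)$ respectively. Ambro–Fujino vanishing gives $1=\chi(\mathcal O_{W'})=r\chi(\mathcal O_W)=r$, a contradiction.

*Step 4: conclusion.* Put $L=\mathcal O_X(-K_X-D)$. Since $\operatorname{Pic}X\cong\mathbb Z$, we have $f^*L\cong L^q$. Tensoring $0\to\mathcal K_D^{n-1}\to\Omega_X^{n-1}\to\omega_D\to0$ with $L$ gives
$$
0\to\mathcal K_D^{n-1}\otimes L\to T_X(-D)\to\mathcal O_D\to0.
$$
By (7), the section $1$ of $\mathcal O_D$ lifts to $T_X(-D)$. Wahl's theorem finishes the proof. ∎

## 6. Proof of Theorem C

### 6.1. Passing to the Cox ring

We recall Cox's construction [Co]. Let $D_1,\dots,D_N$ be the toric prime divisors of $X$. Grade $R=\mathbb C[x_1,\dots,x_N]$ by $\Lambda=\operatorname{Cl}(X)$, with $\deg x_i=a_i=[D_i]$. Nonzero homogeneous polynomials, up to scalars, correspond to effective Weil divisors. The fractions of degree zero form $\mathbb C(X)$.

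The group $G=\operatorname{Hom}(\Lambda,\mathbb C^*)$ is connected, because $\Lambda$ is torsion-free. There is a good quotient $\pi:U\to X$ by $G$, where $\mathbb A^N\setminus U$ is the zero set of $R_a$ for any ample Cartier class $a$.

Put $\mathfrak m=(x_1,\dots,x_N)$. The linear form $w(a)=a\cdot H^{\dim X-1}$ gives every variable a positive integer weight. So every $G$-stable subvariety contains the origin.

**Lemma 6.1.** *After replacing $f$ by an iterate, there is a finite map $F:\mathbb A^N\to\mathbb A^N$ with the following properties:*

*(a) $F^{-1}(U)=U$ and $\pi F=f\pi$;*

*(b) $F^*\mathfrak m\subset\mathfrak m^2$;*

*(c) $(\mathbb A^N,F)$ satisfies (†) for a suitable compactification.*

*Proof.* Choose homogeneous $F_i$ with divisor $f^*D_i$. For a Laurent monomial $x^m$ of degree zero, $f^*(x^m)/\prod F_i^{m_i}$ is a nonzero constant, multiplicative in $m$. Extend this character to $\mathbb Z^N$ and rescale the $F_i$ to make it trivial. Then $F=(F_1,\dots,F_N)$ induces $f^*$ on $\mathbb C(X)$, and $\operatorname{div}(F^*u)=f^*\operatorname{div}(u)$ for nonzero homogeneous $u$.

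We first check finiteness. The map $f^*$ is bijective on $\Lambda_{\mathbb Q}$, so some positive power $y$ of $x_i$ has degree $f^*a$ with $a\in\Lambda$. Choose a Laurent monomial $u$ of degree $a$. Let $T^\delta+\sum_j f^*(c_j)T^{\delta-j}$ be the characteristic polynomial of $y/F^*u$ over $f^*\mathbb C(X)$. Checking at each prime divisor gives $\operatorname{div}(c_j)+j\operatorname{div}(u)\ge0$ when $c_j\neq0$. So $c_ju^j\in R$, and
$$
y^\delta+\sum_jF^*(c_ju^j)\,y^{\delta-j}=0.
$$
Thus $F$ is finite. Since the $F_i$ are homogeneous, $F^{-1}(0)=\{0\}$.

(a) Let $a$ be very ample. The space $F^*R_a\subset R_{f^*a}$ is a base-point-free linear system in an ample class. Its zero set in $\mathbb A^N$ is therefore exactly $\mathbb A^N\setminus U$. So $F^{-1}(U)=U$. The equality $\pi F=f\pi$ holds generically, and hence on $U$.

(b), (c) For each $j$, some $F_i$ contains a pure power of $x_j$. So $(f^*)^{-1}$ permutes the finitely many rays $\mathbb Q_{>0}a_j$. After iterating, $f^*a_i=q_ia_i$. The $q_i$ are positive rational eigenvalues of an integer matrix, so they are integers. In particular $f^*$ is diagonalizable on $\Lambda_{\mathbb Q}$.

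The ample class $f^*H-H$ is a combination of all the $a_i$ with positive coefficients, and its component in the $1$-eigenspace is zero. Applying $w$ to that component shows that every $q_i\ge2$. Similarly, comparing eigencomponents of degrees shows that $F_i$ involves only variables $x_j$ with $q_j=q_i$.

Thus $F$ is a product of finite maps $F_{(q)}$, where $F_{(q)}^*$ multiplies weighted degrees by $q\ge2$. A further iterate satisfies (b). Each $F_{(q)}$ extends to the polarized endomorphism $[x_0^q:F_{(q)}]$ of a weighted projective space, where $x_0$ has weight one. The product of these extensions is int-amplified, which gives (c). ∎

Let $\mathcal Z$ be the set of $G$-stable subvarieties of $\mathbb A^N$ that are totally periodic under $F$. Since $G$ is connected, the components of any $G$-stable totally periodic closed set belong to $\mathcal Z$.

**Lemma 6.2.** *Every $Z\in\mathcal Z$ is smooth and isomorphic to an affine space.*

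*Proof.* The ring $A=\mathcal O(Z)$ and its normalization $A^\nu$ are positively graded by $w$, with degree zero part $\mathbb C$. So $Z^\nu$ has only one point over the origin. By Theorem A under (†), $Z^\nu$ is smooth and unramified over $Z$. Hence $A^\nu/\mathfrak mA^\nu=\mathbb C$, and the graded Nakayama lemma gives $A^\nu=A$. A regular positively graded $\mathbb C$-algebra is a polynomial ring. ∎

For $X=\mathbb P^n$ this already proves linearity, since a smooth cone is a linear space. It remains to find common coordinates.

### 6.2. A criterion for common coordinates

Let $Z_1,\dots,Z_r$ be distinct members of $\mathcal Z$, in order of nondecreasing dimension, such that every component of every $Z_i\cap Z_j$ is in the list. Put
$$
B_i=\bigcup_{j<i}Z_j,\qquad C_i=Z_i\cap B_i,\qquad M_i^p=\mathcal K^p_{C_i}\big/(\mathcal K^p_{Z_i}+\mathcal K^p_{B_i}).
$$
Then $C_i$ is the union of the $Z_j\subset Z_i$ with $j<i$.

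Let $S\subset\mathbb A^N$ be a smooth subvariety of dimension $s$, with conormal module $\mathcal N$. The conormal sequence gives natural maps
$$
\rho:\Omega^{s+k}_{\mathbb A^N}\to\omega_S\otimes\textstyle\bigwedge^k\mathcal N\qquad(k\ge1).
$$
At $x\in S$, the value of $\rho(\beta)$ records the values of $\beta$ on multivectors divisible by a generator of $\bigwedge^sT_xS$.

**Lemma 6.3.** *Let $x\in S$ be a closed point such that every $Z_i$ through $x$ contains $S$. Suppose that, for these $i$ and all $k\ge1$,*
$$
\rho(\mathcal K^{s+k}_{C_i})=\rho(\mathcal K^{s+k}_{Z_i}+\mathcal K^{s+k}_{B_i})\quad\text{near }x.\tag{9}
$$
*Then there are formal coordinates at $x$ in which all $Z_i$ through $x$ are coordinate subspaces, and all $M_i^p$ vanish at $x$. If $S=\{0\}$, the coordinates can be chosen to be homogeneous polynomials.*

*Proof.* Discard the $Z_i$ that miss $x$, and put $Z_0=S$. Given coordinates $t_1,\dots,t_N$ and a set of indices $\sigma$, put $L_\sigma=\{t_l=0:l\notin\sigma\}$. Write $dt_\sigma$ and $\partial_\sigma$ for the corresponding wedge products.

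Suppose inductively that $Z_j=L_{\sigma_j}$ for $0\le j<i$. Let $\beta$ be the union of these $\sigma_j$. Let $\gamma$ be the union of those with $Z_j\subset Z_i$.

First we show that $T_xZ_i\cap T_xL_\beta=T_xL_\gamma$. Let $v$ lie in the left side. Then $\partial_{\sigma_0}\wedge v$ is annihilated by $\mathcal K_{Z_i}$. It is also annihilated by $\mathcal K_{B_i}$, since $v$ is a sum of vectors tangent to the $Z_j$ with $j<i$. By (9), it is annihilated by $\mathcal K_{C_i}$, which contains $dt_{\sigma_0}\wedge dt_l$ for every $l\notin\gamma$. So $v\in T_xL_\gamma$. The other inclusion is clear.

After a linear change of coordinates that is the identity on $L_\beta$, we may therefore assume $T_xZ_i=T_xL_\sigma$ for some $\sigma\supset\sigma_0$.

Next we show that $L_{\sigma\cap\sigma_j}\subset Z_i$ for $j<i$. Put $\mu=\sigma\cap\sigma_j$. The case $\mu=\sigma_0$ is clear. Otherwise $\partial_\mu$ is annihilated by $\mathcal K_{Z_i}$ and $\mathcal K_{B_i}$, and so by $\mathcal K_{C_i}$ by (9). Thus $dt_\mu\notin\mathcal K_{C_i}$. This means that $L_\mu$ lies in a component of $C_i$.

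Now $Z_i$ is a graph $t_l=h_l$ for $l\notin\sigma$, where $h_l$ depends only on the variables indexed by $\sigma$. Each $h_l$ vanishes on $L_{\sigma\cap\sigma_j}$, and hence on $L_{\sigma_j}$. Replacing $t_l$ by $t_l-h_l$ makes $Z_i$ a coordinate subspace and preserves the earlier ones. This completes the induction.

If $S=\{0\}$, all the tangent spaces are $G$-stable, so the linear changes can be chosen homogeneous. By the graded Nakayama lemma, each $h_l$ is then a homogeneous polynomial of the same degree as $t_l$.

Finally, the completed stalk of $\mathcal K^p_{C_i}$ is generated by the monomial forms whose set of variables lies in no $\sigma_i\cap\sigma_j$ with $1\le j<i$. Such a form belongs to $\mathcal K^p_{Z_i}$ if that set is not contained in $\sigma_i$, and to $\mathcal K^p_{B_i}$ otherwise. So $M_i^p$ vanishes at $x$. ∎

### 6.3. Vanishing of the obstructions

**Proposition 6.4.** *All the modules $M_i^p$ are zero.*

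*Proof.* Suppose not. After iterating, all $Z_i$ are totally invariant. The union of the supports of the $M_i^p$ is $G$-stable, and it is totally invariant by Lemma 2.3. Let $S$ be a component of this union, with generic point $\eta$. Then $S\in\mathcal Z$, so $S\cong\mathbb A^s$, and we may assume $F^{-1}(S)=S$. We will prove (9) at $\eta$. Lemma 6.3 at a general point of $S$ then gives a contradiction.

Fix $i$ and $k\ge1$, and put $M=M_i^{s+k}$ and $A=\mathcal O(S)$. Write $\varphi$ for pull-back by $F$ on functions, on forms and on $\bigwedge^k\mathcal N$. Choose a generator $\vartheta$ of $\omega_S$, and write $\varphi(\vartheta)=J\vartheta$ with $0\ne J\in A$. Use $\vartheta$ to regard $\rho$ as a map to $\bigwedge^k\mathcal N$. Then $\rho\circ\varphi=J\cdot(\varphi\circ\rho)$.

Let $P$ be the quotient of $\bigwedge^k\mathcal N$ by the saturation of $\rho(\mathcal K^{s+k}_{Z_i}+\mathcal K^{s+k}_{B_i})$. This saturation is $\varphi$-stable. So $P$ is a torsion-free $A$-module with an action of $\varphi$, and $\rho$ induces an $R$-linear map
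$$
\ell:M\to P,\qquad \ell(\varphi\mu)=J\,\varphi(\ell\mu).
$$
We must show that $\ell=0$.

Since $S$ is smooth at the origin, $\mathcal N/\mathfrak m\mathcal N$ embeds in $\mathfrak m/\mathfrak m^2$. Lemma 6.1(b) then gives $\varphi(\mathcal N)\subset\mathfrak m\mathcal N$. Hence
$$
\varphi^e(P)\subset\mathfrak m^eP\qquad(e\ge1).\tag{10}
$$

The ring $A$ is finite and flat over the polynomial ring $\varphi(A)$, hence free. Choose $b_1,\dots,b_\delta\in R$ restricting to a basis. Let $\tau$ and $\tau_S$ be the normalized traces of $F$ and $F|_S$. Let $b_u^\vee\in\operatorname{Frac}A$ be the dual basis for the trace pairing, so that on $S$
$$
b_v=\sum_u b_u^\vee\,\varphi\bigl(\tau_S(b_ub_v)\bigr).\tag{11}
$$
The different of a finite surjective map of smooth varieties is generated by its Jacobian. So $Jb_u^\vee\in A$.

By (2), $\tau$ acts on $M$. It also acts on $M_\eta$, since $F^{-1}(\eta)=\{\eta\}$. By Lemma 2.2, $\tau$ restricts to $\tau_S$ on functions, so the matrix $(\tau(b_ub_v))$ is invertible over $R_\eta$. By (1), the map
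$$
M_\eta^{\oplus\delta}\to M_\eta,\qquad(\mu_v)\mapsto\sum_vb_v\,\varphi(\mu_v)
$$
is therefore injective. Let $R_\eta$ act on the target through $\varphi$. Then the map is linear, and both sides have the finite length $\delta\cdot\operatorname{length}M_\eta$. So it is bijective.

Given $\mu\in M$, write $\mu=\sum_vb_v\varphi(\mu_v)$ in $M_\eta$. In $P\otimes\operatorname{Frac}A$ we have
$$
\ell(\mu)=J\sum_vb_v\,\varphi(\ell\mu_v),\qquad \ell(\tau(b_u\mu))=\sum_v\tau_S(b_ub_v)\,\ell(\mu_v).
$$
Combining these with (11) gives
$$
\ell(\mu)=\sum_u(Jb_u^\vee)\,\varphi\bigl(\ell(\tau(b_u\mu))\bigr).
$$
Here $\tau(b_u\mu)\in M$ and $Jb_u^\vee\in A$. So $\ell(M)\subset A\cdot\varphi(\ell(M))$. Iterating and using (10), we obtain $\ell(M)\subset\bigcap_e\mathfrak m^eP$. This intersection is zero by Krull's theorem. ∎

**Proof of Theorem C.** Every finite subset of $\mathcal Z$ lies in a list as in §6.2. Indeed, repeatedly adding components of intersections terminates, because dimensions drop. By Proposition 6.4, condition (9) holds for $S=\{0\}$. By Lemma 6.3, the members of the list are coordinate subspaces for homogeneous coordinates $t_1,\dots,t_N$. In particular $\#\mathcal Z\le2^N$, so we may take the list to be all of $\mathcal Z$.

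The $t_i$ form a homogeneous basis of $\mathfrak m/\mathfrak m^2$. After reordering, $\deg t_i=\deg x_i$. So $t=(t_1,\dots,t_N)$ is a $G$-equivariant automorphism of $\mathbb A^N$. It preserves each $R_a$, and hence $U$. It therefore descends to some $g\in\operatorname{Aut}(X)$.

Let $Z\subset X$ be a totally periodic subvariety. By Lemma 6.1(a) and the openness of $F$, the closure of $\pi^{-1}(Z)$ is totally periodic. It is also $G$-stable, so $t$ maps it to a union of coordinate subspaces. Hence $g(Z)$ is torus-stable. Being closed and irreducible, it is an orbit closure. ∎
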